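\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\begin{document}

\title{Transmutations, polynomial bases and complete families of modes of
the Fox--Li operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The modes of a laser resonator are the eigenfunctions of a compact non-normal
integral operator, the model case being the Fox--Li operator with the kernel
$e^{i\omega(x-y)^{2}}$ on $(-1,1)$. The question of their completeness goes
back to the 1960s. We answer it by constructing a transmutation operator which
sends the Legendre polynomials of high degree to the modes. For every real
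$\omega\neq0$ the eigenfunctions, together with at most finitely many
associated functions, form a Riesz basis, and the eigenvalues satisfy
$\lambda_{n}\sim\pi e^{i\omega}(-i\omega/2)^{n}/n!$. Outside a discrete set of
values of $\omega$ the operator is similar to a normal one. The Riesz basis
property is also proved for strip mirrors of any smooth profile, for
rectangular mirrors with a separable profile and for circular mirrors with a
radial one. For an arbitrary centrally symmetric Lipschitz aperture we obtain
completeness for all mirror curvatures outside a set of Hausdorff dimension zero.
\end{abstract}

\section{Introduction}

Since the work of Fox and Li \cite{FoxLi} the field in an open resonator has
been described by the eigenfunctions, or modes, of an integral operator. For
two plane parallel strip mirrors this operator is, up to a constant factor,
\begin{equation}
F_{\omega}u(x)=\int_{-1}^{1}e^{i\omega(x-y)^{2}}u(y)\,dy, \label{FL}
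\end{equation}
where the real number $\omega\neq0$ is proportional to the Fresnel number.
Expansions in modes are routine in laser physics. However, the kernel is
symmetric and not Hermitian, so that neither the completeness of the modes nor
even their existence is automatic (see, e.g., \cite{CochranHinds},
\cite{Siegman}, \cite{TrefethenEmbree}). The confocal resonator is an
exception: its operator is normal and its modes are the prolate spheroidal
functions \cite{BoydGordon}, \cite{SlepianPollak}, \cite{Slepian}. For other
resonators the existence of eigenvalues was studied by Newman and Morgan
\cite{NewmanMorgan}, Cochran \cite{Cochran} and Hochstadt \cite{Hochstadt}.
The strongest statement of this kind known to us is that $F_{\omega}$ has
infinitely many eigenvalues for all $\omega$ outside an unspecified countable
set, see \cite{BBIN}. For large $\omega$ there are results on approximate
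eigenvalues \cite{Landau} and on singular values \cite{BBIN}. We know of no
proof of completeness for (\ref{FL}), and of no proved formula for its
eigenvalues of large index.

Our approach has a parallel in the paper of Campos, Kravchenko and Torba \cite{CKT},
which deals with a different completeness problem with complex coefficients.
They showed that a family of solutions of a Schr\"{o}dinger equation is the
image of a family of polynomials under an invertible Volterra transmutation
operator, or under a product of two such operators. The completeness of the
polynomials then passes to the solutions, although the kernel of the
transmutation remains unknown. We construct an operator which does the same
for the modes. Its principal part is triangular with respect to the degree of
polynomials, and this takes the place of the Volterra property.

As a consequence, for every real $\omega\neq0$ the root functions of
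$F_{\omega}$ form a Riesz basis. We also find the asymptotics of the
eigenvalues, of the modes and of the norms of the spectral projections. The
construction covers stable and unstable resonators with any number of strip,
rectangular or circular mirrors. For centrally symmetric apertures of general
shape we prove less, namely completeness outside a polar set of values of the curvature.

Several known techniques enter the proofs. Triangular factorization modulo
compact operators belongs to the Wiener--Hopf theory \cite{GohbergFeldman},
and the matrix algebra which we use appears in \cite{GKW}. The relation
between the eigenvalues of a finite graded matrix and its triangular factors
is known in numerical analysis \cite{StewartZhang}. Finding a similarity from
a fixed point equation is the method of Friedrichs \cite{Friedrichs}. The last
theorem combines the resolvent argument of Keldysh (see \cite{GohbergKrein})
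with subharmonicity in a parameter, which was used for resonances by
Christiansen \cite{Christiansen}.

Section 2 describes the operators and gives two examples. In Section 3 the
confocal modes are compared with orthogonal polynomials. The transmutation
operator is built in Section 4, and the basis property and the asymptotic
formulas are derived from it in Section 5. Section 6 treats apertures of
general shape, and Section 7 sums up.

\section{Integral operators of open resonators}

Let $\Omega\subset\mathbb{R}^{d}$, $d=1$ or $2$, be a bounded domain, called
the aperture. For a real $c\neq0$ consider in $L_{2}(\Omega)$ the operator
\[
E_{c}u(x)=\int_{\Omega}e^{ic\,x\cdot y}u(y)\,dy.
\]
It is compact. It is also injective, because $E_{c}u$ is the restriction of an
entire Fourier transform. A passage through a resonator with $q$ mirrors is
described by
\begin{equation}
K=e^{\phi_{1}}E_{c_{1}}\,e^{\phi_{2}}E_{c_{2}}\cdots e^{\phi_{q}}E_{c_{q}},
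\label{K}
\end{equation}
where the $c_{j}$ are real and nonzero and the $\phi_{j}$ are bounded
complex-valued functions. The imaginary part of $\phi_{j}$ accounts for the
profile of a mirror, and the real part for its reflectivity.

\begin{definition}
A function $u\neq0$ is a root function of $K$ if $(K-\lambda)^{k}u=0$ for some
$\lambda\in\mathbb{C}$ and $k\in\mathbb{N}$. A family of functions is complete
if its span is dense. It is a Riesz basis if it is the image of an orthonormal
basis under a bounded operator with a bounded inverse.
\end{definition}

\begin{definition}
A bounded operator $T$ with a bounded inverse is a transmutation operator for
the pair $K$, $K_{0}$ if $KT=TK_{0}$.
\end{definition}

Such an operator maps the root functions of $K_{0}$ onto those of $K$.

\begin{example}
\label{ExFL}Two equal spherical mirrors lead to the operator
\[
F_{\omega,g}u(x)=\int_{\Omega}e^{i\omega(g|x|^{2}-2x\cdot y+g|y|^{2})}u(y)\,dy,
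\]
where $g\in\mathbb{R}$ is the curvature parameter. The value $g=1$ gives plane
mirrors and (\ref{FL}), the value $g=0$ gives the confocal resonator, and for
$|g|>1$ the resonator is unstable. Multiplication by $e^{i\omega g|x|^{2}}$
establishes a unitary equivalence between $F_{\omega,g}$ and
\begin{equation}
K=e^{2i\omega g|x|^{2}}E_{-2\omega}. \label{KFL}
\end{equation}
\end{example}

Some assumption on the $\phi_{j}$ is necessary for completeness.

\begin{example}
Let $\Omega$ be the unit disk with polar coordinates $r,\vartheta$, and let
$K=e^{i\vartheta}E_{c}$. The operator $E_{c}$ preserves the subspace of
functions $e^{i\ell\vartheta}v(r)$. By compactness its norm $\delta_{\ell}$ on
this subspace tends to zero as $|\ell|\rightarrow\infty$. Since $K$ raises
$\ell$ by one, $\Vert K^{n}\Vert\leq\sup_{\ell}\delta_{\ell}\cdots\delta
_{\ell+n-1}$, and $\Vert K^{n}\Vert^{1/n}\rightarrow0$. Being injective, $K$
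has no root functions at all.
\end{example}

\section{A complete system of confocal modes}

We treat two apertures simultaneously.

\medskip\noindent(S) \textit{Strip mirrors.} Here $d=1$, $\Omega=(-1,1)$,
$t=x$ and $\Sigma=[-1,1]$. The index $\ell$ takes only the value $0$, and
$\mathcal{H}_{0}=L_{2}(\Omega)$.

\medskip\noindent(C) \textit{Circular mirrors.} Here $d=2$, $\Omega$ is the
unit disk, $t=r^{2}$ and $\Sigma=[0,1]$. For $\ell\in\mathbb{Z}$ the subspace
$\mathcal{H}_{\ell}$ consists of the functions $\pi^{-1/2}r^{|\ell|}
e^{i\ell\vartheta}v(t)$, and we identify such a function with $v$.

\medskip Put $\nu=|\ell|$. In both cases $L_{2}(\Omega)$ is the orthogonal sum
of the spaces $\mathcal{H}_{\ell}=L_{2}(\Sigma,t^{\nu}dt)$. Let $p_{n}
=p_{\ell,n}$, $n\geq0$, be the orthonormal polynomials of $\mathcal{H}_{\ell}$
with positive leading coefficients. On $\Omega$ these are the Legendre and the
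Zernike polynomials. We often omit $\ell$, and we call
\[
h=h(\ell,n)=n+\nu+1
\]
the height of the index $(\ell,n)$. There are finitely many indices of any
given height.

The following facts on Jacobi polynomials can be found in \cite{Szego}. We
have $tp_{n}=a_{n+1}p_{n+1}+b_{n}p_{n}+a_{n}p_{n-1}$ with $a_{0}=0$. In case
(S), $a_{n}=n/\sqrt{4n^{2}-1}$, $b_{n}=0$ and $p_{n}(1)=\sqrt{n+1/2}$. In case (C),
\[
a_{n}=\frac{n(n+\nu)}{(2n+\nu)\sqrt{(2n+\nu)^{2}-1}},\qquad b_{n}=\frac{1}
{2}+\frac{\nu^{2}}{2(2n+\nu)(2n+\nu+2)}
\]
(the last fraction is zero for $\nu=0$), and $p_{n}(1)=\sqrt{2n+\nu+1}$. Up to
$O(1/h)$, the coefficients $a_{n}$ and $b_{n}$ are smooth functions of
$(n,\nu)$ which are homogeneous of degree zero. Hence
\begin{equation}
a_{n+1}-a_{n}\rightarrow0,\qquad b_{n+1}-b_{n}\rightarrow0\qquad\text{as
}h\rightarrow\infty. \label{slow}
\end{equation}

The operator $E_{c}$ preserves $\mathcal{H}_{\ell}$ and acts there as
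$v\mapsto\int_{\Sigma}\kappa(ts)v(s)s^{\nu}ds$. The function $\kappa$ and
some related objects are listed below, with $\partial=d/dt$. The formula for
$\kappa$ in case (C) is the power series of the Bessel function which results
from the angular integration.
\[
\begin{array}
[c]{c|c|c}
& \text{(S)} & \text{(C)}\\\hline
\sigma & ic & -c^{2}/4\\
\kappa(z) & e^{\sigma z} & \pi(ic/2)^{\nu}\sum_{k\geq0}\frac{(\sigma z)^{k}
}{k!\,(k+\nu)!}\\
B & \partial & t^{-\nu}\partial\,t^{\nu+1}\partial\\
\Theta & -\partial(1-t^{2})\partial & -t^{-\nu}\partial\,t^{\nu+1}
(1-t)\partial\\
V & c^{2}t^{2} & c^{2}t/4
\end{array}
\]
In both cases $\Theta p_{n}=\Lambda_{n}p_{n}$ with $\Lambda_{n}=n(n+\nu+1)$,
and we regard $\Theta$ as the selfadjoint operator with this eigenbasis.
Applying $B$ and $\Theta$ to the powers of $t$ one checks that
\begin{equation}
B_{t}\kappa(ts)=\sigma s\,\kappa(ts),\qquad(\Theta+V)_{t}\,\kappa
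(ts)=(\Theta+V)_{s}\,\kappa(ts). \label{comm}
\end{equation}
The second identity is the classical commutation of $E_{c}$ with $\Theta+V$
\cite{SlepianPollak}, \cite{Slepian}. The operator $\Theta+V$ has simple
eigenvalues $\chi_{0}<\chi_{1}<\dots$, and $0\leq\chi_{n}-\Lambda_{n}\leq
c^{2}$ by the minimax principle. Let $\psi_{n}$ be its real orthonormal
eigenfunctions, with $\langle\psi_{n},p_{n}\rangle\geq0$. Then
\[
E_{c}\psi_{n}=\mu_{n}\psi_{n},\qquad\mu_{n}=\mu_{\ell,n}(c)\neq0,
\]
and therefore every $\psi_{n}$ is entire.

\begin{theorem}
\label{ThKnown}\cite{SlepianPollak}, \cite{Widom} In case (S) we have
$|\mu_{0}|>|\mu_{1}|>\dots$, and for fixed $c$
\[
\mu_{n}=\frac{\pi}{n!}\left(  \frac{ic}{4}\right)  ^{n}(1+o(1)),\qquad
n\rightarrow\infty.
\]
\end{theorem}

This is usually stated in the equivalent form $\mu_{n}/(ic)^{n}>0$ and
$\frac{|c|}{2\pi}|\mu_{n}|^{2}\sim\left(  \frac{e|c|}{4n+2}\right)  ^{2n+1}$.
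We also need two estimates which are uniform in $\ell$.

\begin{theorem}
\label{ThConfocal}Let $0<|c|\leq c_{0}$ and $w_{mn}=\langle\psi_{n}
,p_{m}\rangle$. With $h=h(\ell,n)$, for every $k\in\mathbb{N}$
\begin{equation}
|w_{mn}-\delta_{mn}|\leq\frac{C_{k}\,c^{2}}{h\,(1+|m-n|)^{k}}. \label{wmn}
\end{equation}
If $n\geq1$ and $h\geq Cc^{2}$, then
\begin{equation}
|\mu_{n}/\mu_{n-1}|\leq4\,(|c|/h)^{d}. \label{ratio}
\end{equation}
The constant $C$ depends only on $c_{0}$, and $C_{k}$ only on $c_{0}$ and $k$.
\end{theorem}

\begin{proof}
The equation for $\psi_{n}$ gives
\[
(\Lambda_{m}-\Lambda_{n})w_{mn}=\langle(\chi_{n}-\Lambda_{n}-V)\psi_{n}
,p_{m}\rangle.
\]
Here $\chi_{n}-\Lambda_{n}-V$ is a polynomial of degree at most two, bounded
by $c^{2}$ on $\Sigma$, and $|\Lambda_{m}-\Lambda_{n}|\geq h|m-n|$. Thus
\[
|w_{mn}|\leq\frac{c^{2}}{h|m-n|}\sum_{|m^{\prime}-m|\leq2}|w_{m^{\prime}
n}|,\qquad m\neq n.
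\]
Starting from $|w_{m^{\prime}n}|\leq1$ and using this inequality $k$ times we
obtain (\ref{wmn}) for $m\neq n$. For $m=n$ it follows from $0\leq
1-w_{nn}\leq1-w_{nn}^{2}=\sum_{m\neq n}w_{mn}^{2}$.

By the first identity in (\ref{comm}), $\mu_{n}B\psi_{n}=\sigma E_{c}
(t\psi_{n})$. Taking the scalar product with $\psi_{n-1}$ we get
\begin{equation}
|\mu_{n}|\,|\langle B\psi_{n},\psi_{n-1}\rangle|\leq|\sigma|\,|\mu_{n-1}|.
\label{ratio1}
\end{equation}
The operator $B$ lowers the degree, so $B_{mk}:=\langle Bp_{k},p_{m}\rangle$
vanishes for $m\geq k$. For $m<k$ integration by parts gives
\[
B_{mk}=(1-(-1)^{k+m})\,p_{k}(1)p_{m}(1)\ \text{ in (S)},\qquad B_{mk}
=(\Lambda_{k}-\Lambda_{m})\,p_{k}(1)p_{m}(1)\ \text{ in (C)}.
\]
In the second case we used $p_{k}^{\prime}(1)=(\Theta p_{k})(1)=\Lambda
_{k}p_{k}(1)$. Consequently
\[
B_{n-1,n}\geq h^{d}/2,\qquad|B_{mk}|\leq Ch^{d}(1+|m-n|)^{3}(1+|k-n|)^{3}.
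\]
The Jacobi series of an entire function converges locally uniformly in
$\mathbb{C}$ \cite[Theorem 9.1.1]{Szego}, so $B$ can be applied to it
termwise. By (\ref{wmn}),
\[
\langle B\psi_{n},\psi_{n-1}\rangle=\sum_{m,k}B_{mk}\,w_{kn}\,w_{m,n-1}
=B_{n-1,n}+O(c^{2}h^{d-1}).
\]
This is at least $h^{d}/4$ when $h\geq Cc^{2}$. Since $|\sigma|\leq|c|^{d}$,
inequality (\ref{ratio1}) yields (\ref{ratio}).
\end{proof}

\section{Transmutations and systems of orthogonal polynomials}

We keep the assumptions (S) or (C). Let $\mathcal{A}$ be the set of operators
$A$ which preserve every $\mathcal{H}_{\ell}$ and whose entries $A_{mn}^{\ell
}=\langle Ap_{\ell,n},p_{\ell,m}\rangle$ satisfy
\[
\Vert A\Vert_{\mathcal{A}}=\sum_{k\in\mathbb{Z}}\ \sup_{\ell,n}|A_{n+k,n}
^{\ell}|<\infty.
\]
This is a Banach algebra with unit $I$, closed under taking adjoints. Its norm
dominates the operator norm and does not increase when some entries are
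replaced by zeros. All norms in this section are norms in $\mathcal{A}$.

Let $\mathcal{A}_{0}$ consist of those $A\in\mathcal{A}$ for which
$A_{n+k,n}^{\ell}\rightarrow0$ as $h\rightarrow\infty$, for each $k$. It is a
closed two-sided ideal, and we write $A\equiv A^{\prime}$ if $A-A^{\prime}
\in\mathcal{A}_{0}$. Denote by $P_{N}$ the orthogonal projection onto the span
of the polynomials of height at most $N$. For $R\in\mathcal{A}_{0}$ we have
$P_{N}RP_{N}\rightarrow R$ in $\mathcal{A}$. In particular, $R$ is compact.

Define $W_{c}p_{n}=\psi_{n}$ and $D_{c}p_{n}=\mu_{n}p_{n}$. The operator
$W_{c}$ is unitary, and by (\ref{wmn})
\begin{equation}
E_{c}=W_{c}D_{c}W_{c}^{-1},\qquad W_{c}\equiv W_{c}^{-1}\equiv I. \label{WDW}
\end{equation}

Next we factor the remaining operators in (\ref{K}). Write $A=A_{-}+A_{\circ
}+A_{+}$, where the three terms contain the entries with $m>n$, $m=n$ and
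$m<n$ respectively.

\begin{theorem}
\label{ThFactor}Let $\phi\in C^{2}(\Sigma)$ and let $\Phi$ be the operator of
multiplication by $\phi(t)$. Then $\Phi\in\mathcal{A}$ and
\begin{equation}
e^{\Phi}\equiv e^{\Phi_{-}}e^{\Phi_{\circ}}e^{\Phi_{+}}. \label{factor}
\end{equation}
In case (S), with the shift $Sp_{n}=p_{n+1}$,
\begin{equation}
\Phi_{\circ}\equiv\widehat{\phi}(0)I,\qquad\Phi_{-}\equiv\sum_{k\geq1}
\widehat{\phi}(k)S^{k},\qquad\widehat{\phi}(k)=\frac{1}{\pi}\int_{0}^{\pi}
\phi(\cos\theta)\cos k\theta\,d\theta. \label{symbol}
\end{equation}
\end{theorem}

\begin{proof}
Expand $\phi=\sum f_{k}\tau_{k}$ in the Chebyshev polynomials of $\Sigma$,
normalized by $\max_{\Sigma}|\tau_{k}|=1$. Since $\phi\in C^{2}$, we have
$\sum k^{4}|f_{k}|^{2}<\infty$ and hence $\sum k|f_{k}|<\infty$. Let $J$ be
the multiplication by $t$. The operator $\tau_{k}(J)$ has at most $2k+1$
nonzero diagonals, with entries bounded by one. Therefore $\Phi=\sum f_{k}
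\tau_{k}(J)$ converges in $\mathcal{A}$.

Up to sign, the entries of the commutators of $J_{-}$, $J_{\circ}$, $J_{+}$
are $a_{n+1}^{2}-a_{n}^{2}$ and $a_{n+1}(b_{n+1}-b_{n})$. By (\ref{slow}) the
closed unital algebra generated by these three operators is commutative modulo
$\mathcal{A}_{0}$. Each product of the generators has at most one nonzero
diagonal, so together with $\Phi$ this algebra contains $\Phi_{-}$,
$\Phi_{\circ}$ and $\Phi_{+}$. This proves (\ref{factor}).

In case (S) we have $J\equiv(S+S^{\ast})/2$ and $SS^{\ast}\equiv S^{\ast}S=I$.
Thus $\tau_{k}(J)\equiv(S^{k}+S^{\ast k})/2$, which gives (\ref{symbol}).
\end{proof}

\medskip Formulas (\ref{WDW}) and (\ref{factor}) say nothing about small
heights, so we collect these into one block. Fix $N\geq0$. Call the position
of an entry $A_{mn}^{\ell}$ \emph{central} if $m=n$ or if both $(\ell,m)$ and
$(\ell,n)$ have height at most $N$. The other positions are \emph{lower} if
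$m>n$ and \emph{upper} if $m<n$. Accordingly
\[
\mathcal{A}=\mathcal{L}_{N}\oplus\mathcal{C}_{N}\oplus\mathcal{U}_{N}.
\]
The summands are closed subalgebras, and $\mathcal{L}_{N}$, $\mathcal{U}_{N}$
are stable under multiplication by $\mathcal{C}_{N}$ on either side.

\begin{definition}
A bounded diagonal operator $D$ with nonzero entries $\mu_{\ell,n}$ is
$(N,\varepsilon)$-graded if $\mu_{\ell,n}/\mu_{\ell,n-1}\rightarrow0$ as
$h\rightarrow\infty$, and $|\mu_{\ell,m}|\leq\varepsilon|\mu_{\ell,n}|$ for
every lower position.
\end{definition}

For such $D$ the maps
\begin{equation}
\mathcal{L}_{N}\ni X\mapsto DXD^{-1},\qquad\mathcal{U}_{N}\ni Y\mapsto
D^{-1}YD, \label{conj}
\end{equation}
understood entrywise, have norm at most $\varepsilon$ and take values in
$\mathcal{A}_{0}$.

\begin{remark}
\label{RemGraded}Given $\varepsilon>0$, the operator $D_{c}$ is
$(N,\varepsilon)$-graded for all large $N$. Indeed, by (\ref{ratio}) only
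finitely many ratios $|\mu_{\ell,n}/\mu_{\ell,n-1}|$ exceed one. If $C_{\ast}$
is their product, then at a lower position $|\mu_{\ell,m}/\mu_{\ell,n}|\leq
C_{\ast}|\mu_{\ell,m}/\mu_{\ell,m-1}|$ and $h(\ell,m)>N$. In case (S) we have
$C_{\ast}=1$ by Theorem \ref{ThKnown}, so one value of $N$ serves for all
$0<|c|\leq c_{0}$.
\end{remark}

The next statement turns approximate factorizations into an exact intertwining
relation. The index $j$ is taken modulo $q$.

\begin{theorem}
\label{ThFixed}For every $C\geq1$ there is $\varepsilon_{0}>0$, independent of
$N$, with the following property. Let $\varepsilon\leq\varepsilon_{0}$ and let
$D_{1},\dots,D_{q}$ be $(N,\varepsilon)$-graded. Suppose that
\[
M_{j}\in\mathcal{A},\qquad L_{j}\in I+\mathcal{L}_{N},\qquad\Delta_{j}
\in\mathcal{C}_{N},\qquad U_{j}\in I+\mathcal{U}_{N},
\]
that $L_{j}$ and $\Delta_{j}$ are invertible in $\mathcal{A}$, that the norms
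of $M_{j}$, $L_{j}^{\pm1}$, $\Delta_{j}^{\pm1}$, $U_{j}$ do not exceed $C$,
and that
\begin{equation}
M_{j}U_{j}\equiv L_{j}\Delta_{j},\qquad\Vert M_{j}U_{j}-L_{j}\Delta_{j}
\Vert\leq\varepsilon. \label{residual}
\end{equation}
Then there are invertible elements $T_{j}\in\mathcal{A}$ and $\Delta
_{j}^{\prime}\in\mathcal{C}_{N}$ such that
\begin{equation}
M_{j}D_{j}T_{j+1}=T_{j}\Delta_{j}^{\prime}D_{j},\qquad T_{j}\equiv
L_{j},\qquad\Delta_{j}^{\prime}\equiv\Delta_{j},\qquad\Vert(\Delta_{j}
^{\prime})^{\pm1}\Vert\leq2C. \label{exact}
\end{equation}
\end{theorem}

\begin{proof}
The unknown is $Z=(Z_{1},\dots,Z_{q})\in\mathcal{A}_{0}^{q}$, with the norm
$\max\Vert Z_{j}\Vert$. Let $X_{j}$, $G_{j}$, $Y_{j}$ be the lower, central
and upper parts of $Z_{j}$. The inverse of the block diagonal operator
$\Delta_{j}$ lies in $\mathcal{C}_{N}$, so
\[
L_{j}^{\prime}=L_{j}(I+X_{j}),\qquad\Delta_{j}^{\prime}=(I+G_{j})\Delta
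_{j},\qquad U_{j}^{\prime}=U_{j}(I-\Delta_{j}^{-1}Y_{j}\Delta_{j})
\]
belong to $I+\mathcal{L}_{N}$, $\mathcal{C}_{N}$ and $I+\mathcal{U}_{N}$. Put
\[
T_{j}=L_{j}^{\prime}+D_{j-1}^{-1}(U_{j-1}^{\prime}-I)D_{j-1},\qquad
\widetilde{T}_{j}=U_{j}^{\prime}+D_{j}(L_{j+1}^{\prime}-I)D_{j}^{-1}.
\]
For every $Z$ we have $D_{j}T_{j+1}=\widetilde{T}_{j}D_{j}$, both sides being
equal to $D_{j}L_{j+1}^{\prime}+U_{j}^{\prime}D_{j}-D_{j}$. It is therefore
enough to achieve $M_{j}\widetilde{T}_{j}=T_{j}\Delta_{j}^{\prime}$.
Substitution gives
\[
L_{j}^{-1}\bigl(T_{j}\Delta_{j}^{\prime}-M_{j}\widetilde{T}_{j}\bigr)\Delta
_{j}^{-1}=Z_{j}+X_{j}G_{j}+\mathcal{R}_{j}(Z),
\]
where
\[
L_{j}\mathcal{R}_{j}(Z)\Delta_{j}=(T_{j}-L_{j}^{\prime})\Delta_{j}^{\prime
}-M_{j}(\widetilde{T}_{j}-U_{j}^{\prime})-(M_{j}U_{j}-L_{j}\Delta
_{j})(I-\Delta_{j}^{-1}Y_{j}\Delta_{j}).
\]
Each of the three terms is a polynomial in $Z$ of degree at most two, and each
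contains one of the maps (\ref{conj}) or the difference from (\ref{residual}).
Hence $\mathcal{R}_{j}$ takes values in $\mathcal{A}_{0}$, and on the unit
ball both its norm and its Lipschitz constant are at most $C_{1}\varepsilon$,
with $C_{1}$ depending only on $C$.

For small $\varepsilon$ the map $Z\mapsto(-X_{j}G_{j}-\mathcal{R}_{j}(Z))_{j}$
is thus a contraction of the closed ball of radius $2C_{1}\varepsilon$ into
itself. Its fixed point gives the first relation in (\ref{exact}). The
differences $T_{j}-L_{j}$ and $\Delta_{j}^{\prime}-\Delta_{j}$ lie in
$\mathcal{A}_{0}$ and have norms $O(\varepsilon)$, which gives the other assertions.
\end{proof}

\medskip We can now construct the transmutation.

\begin{theorem}
\label{ThMain}In case (S) or (C) let $K$ be the operator (\ref{K}), where
$\phi_{j}=\phi_{j}(t)$ belong to $C^{2}(\Sigma)$. Then there are a number $N$,
an operator $K_{0}\in\mathcal{C}_{N}$ and a transmutation operator $T$ for the
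pair $K$, $K_{0}$ such that $T^{\pm1}\in\mathcal{A}$ and
\begin{equation}
T\equiv e^{(\Phi_{1})_{-}}. \label{principal}
\end{equation}
For $h(\ell,n)>N$ the function $Tp_{\ell,n}$ is an eigenfunction of $K$, and
its eigenvalue satisfies
\begin{equation}
\lambda_{\ell,n}=(1+o(1))\prod_{j=1}^{q}\mu_{\ell,n}(c_{j})\exp\langle\phi
_{j}p_{\ell,n},p_{\ell,n}\rangle,\qquad h\rightarrow\infty. \label{eig}
\end{equation}
\end{theorem}

\begin{proof}
Write $W_{j}=W_{c_{j}}$, $W_{0}=W_{q}$ and $D_{j}=D_{c_{j}}$. By (\ref{WDW}),
\[
W_{q}^{-1}KW_{q}=M_{1}D_{1}\cdots M_{q}D_{q},\qquad M_{j}=W_{j-1}^{-1}
e^{\Phi_{j}}W_{j}.
\]
Fix $j$ and omit it. The operator $M$ is invertible in $\mathcal{A}$, and by
(\ref{WDW}) and (\ref{factor})
\[
M=e^{\Phi_{-}}\bigl(e^{\Phi_{\circ}}+R\bigr)e^{\Phi_{+}},\qquad R\in
\mathcal{A}_{0}.
\]
The operators $\Gamma_{N}=e^{\Phi_{\circ}}+P_{N}RP_{N}\in\mathcal{C}_{N}$
converge to the invertible middle factor. For large $N$ they are therefore
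invertible, with uniformly bounded inverses.

Let $A_{N}$ and $A_{N}^{\prime}$ be the central parts of $e^{\Phi_{-}}$ and
$e^{\Phi_{+}}$. Taking the central part is multiplicative on $\mathcal{L}
_{N}\oplus\mathcal{C}_{N}$ and on $\mathcal{C}_{N}\oplus\mathcal{U}_{N}$.
Hence the inverses of $A_{N}$ and $A_{N}^{\prime}$ are the central parts of
$e^{-\Phi_{-}}$ and $e^{-\Phi_{+}}$. All four operators have norms at most
$e^{\Vert\Phi\Vert}$ and differ from $I$ in finitely many entries. Set
\[
L=e^{\Phi_{-}}A_{N}^{-1},\qquad\Delta=A_{N}\Gamma_{N}A_{N}^{\prime},\qquad
U=e^{-\Phi_{+}}A_{N}^{\prime}.
\]
These belong to $I+\mathcal{L}_{N}$, $\mathcal{C}_{N}$ and $I+\mathcal{U}_{N}
$, and they obey the bounds of Theorem \ref{ThFixed} with a constant $C$
independent of $N$. Moreover, $L\equiv e^{\Phi_{-}}$, $\Delta\equiv
e^{\Phi_{\circ}}$, and
\[
MU-L\Delta=e^{\Phi_{-}}(R-P_{N}RP_{N})A_{N}^{\prime}
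\]
lies in $\mathcal{A}_{0}$ and tends to zero as $N\rightarrow\infty$.

In view of Remark \ref{RemGraded}, Theorem \ref{ThFixed} applies for large
$N$. Using (\ref{exact}) for $j=q,q-1,\dots,1$ we find that $KT=TK_{0}$ with
\[
T=W_{q}T_{1},\qquad K_{0}=\Delta_{1}^{\prime}D_{1}\cdots\Delta_{q}^{\prime
}D_{q}.
\]
Relation (\ref{principal}) follows from $T_{1}\equiv L_{1}$. Above the height
$N$ all factors of $K_{0}$ are diagonal. The entries of $\Delta_{j}^{\prime}$
are $\exp\langle\phi_{j}p_{\ell,n},p_{\ell,n}\rangle+o(1)$, and the
exponentials are bounded away from zero. This gives (\ref{eig}).
\end{proof}

\section{Complete families of modes}

The basis property of the polynomials now passes to the modes.

\begin{theorem}
\label{ThRiesz}Every operator $K$ from Theorem \ref{ThMain} has a Riesz basis
of $L_{2}(\Omega)$ consisting of root functions, all but finitely many of
which are eigenfunctions. In particular, this holds for $F_{\omega,g}$ on the
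interval and on the disk, for all real $\omega\neq0$ and $g$.
\end{theorem}

\begin{proof}
The range of $P_{N}$ is finite-dimensional and invariant under $K_{0}$. A
Jordan basis of $K_{0}$ in this range, together with the polynomials of height
greater than $N$, is a Riesz basis of root functions of $K_{0}$. Its image
under $T$ is the required basis. The last assertion follows from Example
\ref{ExFL}.
\end{proof}

\medskip For strip mirrors the transmutation also describes the high modes
explicitly. We number the eigenvalues $\lambda_{0},\lambda_{1},\dots$ in the
order of nonincreasing modulus, counting algebraic multiplicities.

\begin{theorem}
\label{ThAsympt}In case (S), for $K$ as in Theorem \ref{ThMain}, the
eigenvalue $\lambda_{n}$ is algebraically simple for all large $n$, and
\[
\lambda_{n}=(1+o(1))\prod_{j=1}^{q}\frac{\pi}{n!}\left(  \frac{ic_{j}}
{4}\right)  ^{n}\exp\left(  \frac{1}{\pi}\int_{-1}^{1}\frac{\phi_{j}
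(x)\,dx}{\sqrt{1-x^{2}}}\right)  .
\]
Define $\alpha_{k}^{\pm}$ by $\exp\bigl(\pm\sum_{k\geq1}\widehat{\phi}
_{1}(k)\zeta^{k}\bigr)=\sum_{k\geq0}\alpha_{k}^{\pm}\zeta^{k}$. Then the
eigenfunction $u_{n}=Tp_{n}$ and the spectral projection $\Pi_{n}$ satisfy
\[
\Bigl\Vert u_{n}-\sum_{k\geq0}\alpha_{k}^{+}p_{n+k}\Bigr\Vert_{L_{2}
}\rightarrow0,\qquad\Vert\Pi_{n}\Vert^{2}\rightarrow\sum_{k\geq0}|\alpha
_{k}^{+}|^{2}\cdot\sum_{k\geq0}|\alpha_{k}^{-}|^{2}.
\]
\end{theorem}

\begin{proof}
The eigenvalues of $K_{0}$ are the $N$ nonzero eigenvalues of its first block
and the numbers $\lambda_{0,n}$, $n\geq N$. By (\ref{eig}) and (\ref{ratio}),
$\lambda_{0,n+1}/\lambda_{0,n}\rightarrow0$. Hence for large $n$ the
eigenvalue $\lambda_{0,n}$ is simple and equals $\lambda_{n}$. Its asymptotics
follows from (\ref{eig}), (\ref{symbol}) and Theorem \ref{ThKnown}.

By (\ref{principal}) and (\ref{symbol}) the operators $T^{\pm1}-\sum\alpha
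_{k}^{\pm}S^{k}$ are compact, while $p_{n}\rightarrow0$ weakly. This gives the
formula for $u_{n}$ and shows that
\[
\Vert Tp_{n}\Vert^{2}\rightarrow\sum|\alpha_{k}^{+}|^{2},\qquad\Vert
(T^{-1})^{\ast}p_{n}\Vert^{2}\rightarrow\sum|\alpha_{k}^{-}|^{2}.
\]
It remains to note that $\Pi_{n}u=\langle u,(T^{-1})^{\ast}p_{n}\rangle
\,Tp_{n}$.
\end{proof}

\begin{example}
For the operator (\ref{KFL}) we have $\phi(\cos\theta)=i\omega g(1+\cos
2\theta)$, so the generating functions are $\exp(\pm i\omega g\zeta^{2}/2)$.
Thus for $F_{\omega,g}$ on $(-1,1)$
\[
\lambda_{n}\sim\frac{\pi e^{i\omega g}}{n!}\left(  -\frac{i\omega}{2}\right)
^{n},\qquad\Vert\Pi_{n}\Vert\rightarrow\sum_{k\geq0}\frac{(\omega g/2)^{2k}
}{k!^{2}}=I_{0}(\omega g),
\]
where $I_{0}$ is the modified Bessel function. Up to $o(1)$ in $L_{2}$, the
$n$-th mode is
\[
e^{-i\omega gx^{2}}\sum_{k\geq0}\frac{(i\omega g/2)^{k}}{k!}\,p_{n+2k}(x).
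\]
In laser physics $\Vert\Pi_{n}\Vert^{2}$ is called the Petermann factor (see
\cite{Berry}). It stays bounded as $n\rightarrow\infty$, but for $g\neq0$ its
limit grows exponentially with $|\omega|$. The basis is therefore badly
conditioned at large Fresnel numbers.
\end{example}

Associated functions can occur only for isolated values of $\omega$.

\begin{theorem}
\label{ThSimple}Let $\Omega=(-1,1)$ and $g\in\mathbb{R}$. Every bounded
interval contains at most finitely many $\omega\neq0$ for which $F_{\omega,g}$
has an algebraically multiple eigenvalue. For all other real $\omega\neq0$ the
eigenfunctions form a Riesz basis, and $F_{\omega,g}$ is similar to a normal operator.
\end{theorem}

\begin{proof}
By complex conjugation we may assume $0<\omega<\omega_{0}$, with $\omega_{0}$
arbitrary. We follow the proof of Theorem \ref{ThMain} for the operator
(\ref{KFL}).

As $\omega\rightarrow0$, estimate (\ref{wmn}) shows that $M\rightarrow I$ in
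$\mathcal{A}$, and likewise $\Phi,R\rightarrow0$. By (\ref{ratio}) the
operator $D$ is $(0,\varepsilon)$-graded with $\varepsilon\rightarrow0$. For
small $\omega$ we can thus take $N=0$, and then all eigenvalues have different moduli.

On the whole interval $0<\omega<\omega_{0}$ the operators $W_{c}^{\pm1}-I$
stay in a compact subset of $\mathcal{A}_{0}$, by (\ref{wmn}). The same is
then true of $R$, so that $P_{N}RP_{N}\rightarrow R$ uniformly in $\omega$.
The norms of $M^{\pm1}$ and $\Phi$ are uniformly bounded as well. With Remark
\ref{RemGraded} this allows us to choose $C$, $\varepsilon<1/(4C^{2})$ and
$N\geq1$ independently of $\omega$. By (\ref{exact}), the eigenvalues of the
first block of $K_{0}=\Delta^{\prime}D$ have moduli at least $|\mu
_{N-1}|/(2C)$. The other eigenvalues have strictly decreasing moduli, not
exceeding $2C|\mu_{N}|<|\mu_{N-1}|/(2C)$.

So only the $N$ largest eigenvalues can be multiple, and they are separated in
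modulus from the rest of the spectrum. Since $F_{\omega,g}$ is analytic in
$\omega$, the monic polynomial with these $N$ roots has real-analytic
coefficients on $(0,\omega_{0})$ \cite[Chapter VII, \S 1.3]{Kato}. Its
discriminant does not vanish for small $\omega$. Hence the zeros of the
discriminant can accumulate only at $\omega_{0}$, which was arbitrary. The
last assertion follows from Theorem \ref{ThRiesz}.
\end{proof}

\medskip Rectangular mirrors are treated, as in \cite{CKT}, by a product of
two transmutations acting in different variables.

\begin{theorem}
Let $K^{\prime}$ and $K^{\prime\prime}$ be two operators of type (S) from
Theorem \ref{ThMain}. Then $K^{\prime}\otimes K^{\prime\prime}$ has a Riesz
basis of root functions. In particular, $F_{\omega,g}$ has such a basis on
every rectangle, for all real $\omega\neq0$ and $g$.
\end{theorem}

\begin{proof}
The bases $\{u_{m}^{\prime}\}$ and $\{u_{n}^{\prime\prime}\}$ of Theorem
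\ref{ThRiesz} are the images of $\{p_{n}\}$ under two invertible operators.
The tensor product of these operators sends $p_{m}(x_{1})p_{n}(x_{2})$ to
$u_{m}^{\prime}(x_{1})u_{n}^{\prime\prime}(x_{2})$, so the latter functions
form a Riesz basis. On a tensor product of two root subspaces, $K^{\prime
}\otimes K^{\prime\prime}$ is a scalar plus a sum of commuting nilpotent
operators. Hence these functions are root functions.

In Cartesian coordinates parallel to the sides of a rectangle the kernel of
$F_{\omega,g}$ is a product of two one-dimensional kernels. An affine change
of variable and a conjugation as in Example \ref{ExFL} bring each of them to
the form $e^{\phi}E_{c}$ on $(-1,1)$, with a polynomial $\phi$.
\end{proof}

\section{Apertures of general shape}

For a general planar aperture we have no analogue of the gaps (\ref{ratio}).
The factorization of Section 4 still holds in a weaker form, with an error
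which is controlled in the trace norm $\Vert\cdot\Vert_{1}$. This is enough
for completeness at most values of a parameter. Recall that a set is polar if
some subharmonic function $v\not\equiv-\infty$ equals $-\infty$ on it. Polar
sets have Hausdorff dimension zero. In this section $\Vert\cdot\Vert$ denotes
the $L_{2}$ norm or the operator norm.

\begin{theorem}
\label{ThGeneral}Let $\Omega\subset\mathbb{R}^{2}$ be a bounded Lipschitz
domain with $\Omega=-\Omega$, let $c\neq0$ be real and let $\phi\in
C^{3}(\mathbb{R}^{2})$ be complex-valued. Then the root functions of
$K_{\tau}=e^{\tau\phi}E_{c}$ are complete in $L_{2}(\Omega)$ for all $\tau
\in\mathbb{C}$ outside a polar set. In particular, for each real $\omega\neq0$
the root functions of $F_{\omega,g}$ are complete for all real $g$ outside a
set of Hausdorff dimension zero.
\end{theorem}

\begin{proof}
The operator $E=E_{c}$ commutes with the reflection $x\mapsto-x$, and their
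product is $E^{\ast}$. So $E$ is normal. Let $\{\psi_{j}\}$ be an orthonormal
eigenbasis, with $E\psi_{j}=\mu_{j}\psi_{j}$ and $|\mu_{j}|=e^{-s_{j}}$.

\textit{Step 1. Comparison with polynomials.} Replace $e^{icx\cdot y}$ by the
first $n$ terms of the exponential series. The resulting operator $E^{(n)}$
maps into the polynomials of degree less than $n$, so its rank is at most
$n^{2}$. The norm of $E-E^{(n)}$ from $L_{2}(\Omega)$ to $H^{1}(\Omega)$ is at
most $C^{n}/n!$. Taking $n=\lceil2s/\log s\rceil$ we obtain, for large $s$,
\begin{equation}
\#\{j:s_{j}\leq s\}\leq Cs^{2}/\log^{2}s. \label{count}
\end{equation}

Every point of $\Omega$ lies in a closed parallelogram of a fixed size and
shape contained in $\overline{\Omega}$. Expanding a polynomial $p$ of degree
less than $n$ in products of Legendre polynomials on this parallelogram, we
get $\sup_{\Omega}|\nabla p|\leq Cn^{4}\Vert p\Vert$. For large $s_{j}$ and
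$n=\lceil s_{j}\rceil$ the function $\psi_{j}$ differs from the polynomial
$\mu_{j}^{-1}E^{(n)}\psi_{j}$ by at most one in $H^{1}(\Omega)$. Hence for all $j$
\begin{equation}
\Vert\nabla\psi_{j}\Vert\leq C(2+|s_{j}|)^{4}. \label{markov}
\end{equation}

\textit{Step 2. A commutator estimate.} For $s>0$ let $P$ be the orthogonal
projection onto the span of the $\psi_{j}$ with $s_{j}\leq s$, and let
$Q=I-P$. Put
\[
\eta(s)=1+\sum_{j}\min\bigl(1,\,(2+|s_{j}|)^{4}e^{-|s-s_{j}|}\bigr).
\]
We have $\Vert Pu\Vert\leq e^{s}\Vert Eu\Vert$ and $icE(x_{k}\psi_{j})=\mu
_{j}\partial_{k}\psi_{j}$ for $k=1,2$. Together with (\ref{markov}) this gives
\[
\Vert\lbrack P,x_{k}]\Vert_{1}\leq2\sum_{s_{j}>s}\Vert Px_{k}\psi_{j}\Vert\leq
C\eta(s).
\]
We may assume that $\phi$ has compact support. Then its Fourier transform is
integrable with the weight $1+|\xi|$. Since $\Vert\lbrack P,e^{i\xi\cdot
x}]\Vert_{1}\leq\Vert\lbrack P,\xi\cdot x]\Vert_{1}$, it follows that
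\begin{equation}
\Vert Q\phi P\Vert_{1}\leq\Vert\lbrack P,\phi]\Vert_{1}\leq C\eta(s).
\label{QphiP}
\end{equation}

Consider $\int_{a}^{2a}\eta(s)ds$ for large $a$. Each term with $s_{j}\leq3a$
contributes $O(\log a)$. The other terms contribute at most $\sum
(2+|s_{j}|)^{4}e^{-s_{j}/3}$, which is finite by (\ref{count}). By
(\ref{count}) again, the integral is $O(a^{2}/\log a)$. We can therefore
choose a sequence $\mathcal{S}$ of values of $s$, tending to infinity, such that
\begin{equation}
\sum_{s\in\mathcal{S}}\eta(s)/s<\infty. \label{sum}
\end{equation}

\textit{Step 3. Factorization.} For $|z|=e^{s}$ the operator $\Xi=Q-zEP$ has
an inverse of norm at most one, and
\[
(I-zK_{\tau})\Xi^{-1}=Q+e^{\tau\phi}P-ze^{\tau\phi}EQ-(zE)^{-1}P.
\]
Here $\Vert zEQ\Vert_{1}+\Vert(zE)^{-1}P\Vert_{1}=\sum e^{-|s-s_{j}|}\leq
\eta(s)$, and
\[
Q+e^{\tau\phi}P-e^{\tau P\phi P}=\tau\int_{0}^{1}e^{\beta\tau\phi}\,Q\phi
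P\,e^{(1-\beta)\tau P\phi P}d\beta.
\]
Consequently, by (\ref{QphiP}),
\begin{equation}
I-zK_{\tau}=e^{\tau P\phi P}\,G(z,\tau)\,\Xi,\qquad\Vert G(z,\tau)-I\Vert
_{1}\leq C(\tau)\eta(s), \label{G}
\end{equation}
where $C(\tau)$ is locally bounded and does not depend on $s$ or $z$.

The function $\det G(z,\tau)$ is entire in $\tau$. Hence
\[
v_{s}(\tau)=\frac{1}{2\pi}\int_{0}^{2\pi}\log|\det G(e^{s+i\theta}
,\tau)|\,d\theta
\]
is subharmonic, and $v_{s}(\tau)\leq C(\tau)\eta(s)$. Moreover, $v_{s}(0)=0$
by Jensen's formula, because
\[
\det G(z,0)=\prod_{s_{j}>s}(1-z\mu_{j})\prod_{s_{j}\leq s}\bigl(1-(z\mu
_{j})^{-1}\bigr).
\]
Let $v=\sum_{s\in\mathcal{S}}v_{s}/s$. By (\ref{sum}), on each disk this is a
constant plus a series of nonpositive subharmonic functions. Thus $v$ is
subharmonic and $v(0)=0$, so the set $\{v=-\infty\}$ is polar. Fix $\tau$
outside it. Then $v_{s}(\tau)=o(s)$ along $\mathcal{S}$.

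\textit{Step 4. Completeness.} Let $f$ be orthogonal to all root functions of
$K_{\tau}$, and let $u\in L_{2}(\Omega)$. The principal parts of the resolvent
take values in the root subspaces, so
\[
\Psi(z)=\langle(I-zK_{\tau})^{-1}u,f\rangle
\]
is entire. We use the inequality $|\det G|\,\Vert G^{-1}\Vert\leq\exp\Vert
G-I\Vert_{1}$ \cite[Chapter V, \S 5]{GohbergKrein}. By (\ref{G}) it gives
\[
\log^{+}|\Psi(z)|\leq C\eta(s)-\log|\det G(z,\tau)|,\qquad|z|=e^{s}.
\]
Along $\mathcal{S}$ the mean of $\log^{+}|\Psi|$ over this circle is thus
$o(s)$. By the Poisson inequality, $|\Psi|\leq e^{o(s)}$ on $|z|=e^{s}/2$.
Cauchy's estimate now shows that $\langle K_{\tau}u,f\rangle=\Psi^{\prime
}(0)=0$. Since $u$ is arbitrary and $K_{\tau}^{\ast}$ is injective, $f=0$.

For $F_{\omega,g}$ take $\phi=2i\omega|x|^{2}$, $c=-2\omega$ and $\tau=g$.
\end{proof}

\begin{remark}
We have not proved that the exceptional set in Theorem \ref{ThGeneral} is
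empty. Thus for plane mirrors, $g=1$, completeness is established here for the
interval, the rectangle and the disk, but not, for instance, for an ellipse.
Also, our asymptotic formulas are for fixed $\omega$. They do not describe the
largest eigenvalues in the limit $\omega\rightarrow\infty$ considered in
\cite{Landau} and \cite{BBIN}.
\end{remark}

\section{Conclusions}

Apart from a finite-dimensional block, the modes of a resonator with smooth
strip or radially symmetric circular mirrors are transmuted orthogonal
polynomials. The transmutation is bounded and invertible, and it differs by a
compact operator from an explicit triangular one. This settles the
completeness problem for the Fox--Li operator at every Fresnel number, in the
stronger form of a Riesz basis. Every square integrable field has an
unconditionally convergent expansion in root functions, and for strip mirrors
these are all eigenfunctions except at isolated Fresnel numbers. For general
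centrally symmetric apertures completeness holds outside a polar set of
curvatures, and the basis property remains open.

\end{document}
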